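\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Y}{\mathbf Y}

\begin{document}

\title{Rational growth and strong contraction in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of an orientable surface of finite type has a finite generating set whose growth series is a rational function. For the same generating set, the geodesic words form a regular language, word geodesics project to unparametrized quasi-geodesics in the curve graphs of all subsurfaces, and every pseudo-Anosov element is strongly contracting. This settles the existence parts of a question of Farb and of a question recorded by Ding and Yang.
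\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $\Sigma$ be a connected orientable surface of genus $g$ with $n$ punctures. We assume $3g-3+n\ge 2$, since otherwise its mapping class group $\Mod(\Sigma)$ is virtually free. A finite symmetric generating set $S$ determines a word length $\|\cdot\|_S$, a word metric $d_S$, and a \emph{growth series} $\sum_{h}t^{\|h\|_S}$.

Cannon's theory of cone types \cite{Can84} shows that the growth series of a hyperbolic group is always rational. Charney \cite{Cha95} proved rationality for braid groups with their Garside generators, and Stoll \cite{Sto96} showed that rationality can depend on the generating set. Mapping class groups are automatic by a theorem of Mosher \cite{Mos95}, but an automatic structure that is not geodesic does not compute word length. Farb \cite{Far06} asked whether the mapping class group has rational growth for some generating set, or for all of them.

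A related problem concerns the shape of word geodesics. The distance formula of Masur--Minsky \cite{MM00} describes $d_S$ up to a multiplicative error, and this error has geometric effects. Rafi--Verberne \cite{RV21} found a generating set for which word geodesics backtrack in the curve graph and a pseudo-Anosov axis fails to be strongly contracting. For arbitrary $S$, such axes are weakly contracting by Duchin--Rafi \cite{DR09}. Ding--Yang \cite{DY26} proved that, in any finitely generated acylindrically hyperbolic group, shortest projection to a WPD axis in the word metric sublinearly tracks the projection in the hyperbolic space. For mapping class groups the error is logarithmic, and they determine the growth of balls up to a polynomial factor. They record two open problems. Does some Cayley graph of $\Mod(\Sigma)$ have a strongly contracting element? Does some generating set admit a geodesic combing by a finite-state automaton?

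The closest positive results are the following. Calvez--Wiest \cite{CW24} proved strong contraction for braid groups modulo their centers, using Garside structures. For general $\Sigma$, Haettel--Hoda--Petyt \cite{HHP23} constructed a proper cobounded action on an injective metric space, in which pseudo-Anosov elements are strongly contracting by Sisto--Zalloum \cite{SZ}. That construction does not provide a word metric.

\subsection{Rational growth}
Our first result answers the existence part of Farb's question.

\begin{mainthm}[Rational growth]\label{ThmA}
The group $\Mod(\Sigma)$ has a finite symmetric generating set $S$ with the following properties.
\begin{enumerate}
\item The language of all geodesic words over $S$ is regular.
\item There is a prefix-closed regular language of geodesic words that represents every element exactly once.
\item The growth series is a rational function. So is $\sum_{h\in Z}t^{\|h\|_S}$ whenever $Z$ is a finite-index subgroup, the stabilizer of a multicurve, or a product of finitely many cosets of such subgroups.
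\end{enumerate}
\end{mainthm}

In particular, the sizes of spheres eventually satisfy a linear recurrence. Assertion (2) is a geodesic combing in the sense of Calegari \cite{Cal13}, to whom Ding--Yang refer. We do not assert that this combing has the fellow traveller property.

\subsection{Bounded projection tracking}
For a subgroup $H$, let $\mathrm{Pr}^S_H(x)$ be the set of elements of $H$ closest to $x$ in the word metric. Let $\mathrm{Pr}^{\C}_H(x)$ be the set of those closest to $x$ after applying an orbit map to the curve graph. Recall that $H$ is \emph{strongly contracting} if the diameter of $\mathrm{Pr}^S_H(x)\cup \mathrm{Pr}^S_H(z)$ is uniformly bounded for $d_S(x,z)\le d_S(x,H)$.

\begin{mainthm}[Strong contraction]\label{ThmB}
The generating set in Theorem \ref{ThmA} also has the following properties.
\begin{enumerate}
\item Word geodesics project to unparametrized quasi-geodesics, with uniform constants, in the curve graph of every essential subsurface.
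\item Let $H$ be generated by a pseudo-Anosov element or, more generally, be a convex cocompact subgroup. Then $H$ is strongly contracting, and
\[
\sup_{x\in\Mod(\Sigma)}\ \diam_S\bigl(\mathrm{Pr}^S_H(x)\cup\mathrm{Pr}^{\C}_H(x)\bigr)<\infty .
\]
\end{enumerate}
\end{mainthm}

Thus the tracking function of \cite{DY26} can be taken constant for this generating set. The counting theory of strongly contracting elements, such as \cite{Yan19,GY22}, now applies to a Cayley graph of $\Mod(\Sigma)$.

\begin{rem}
The set $S$ is large and is not given explicitly. By \cite{RV21}, Theorem \ref{ThmB} cannot be expected for arbitrary generating sets. We do not decide whether every generating set has rational growth, or whether every generating set admits some strongly contracting element.
\end{rem}

\subsection{Word metrics of finite type}
Both theorems follow from one exact finiteness statement. Call two mapping classes $x,z$ \emph{$K$-opposite} if their subsurface projection distances satisfy
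\[
d_Y(x,1)+d_Y(1,z)-d_Y(x,z)\le K
\]
for every essential subsurface $Y$. Informally, the identity lies on a hierarchy path from $x$ to $z$.

\begin{mainthm}[Finite type]\label{ThmC}
The group $\Mod(\Sigma)$ has a finite symmetric generating set $S$ with the following property. For every $K$ there is a finite partition of $\Mod(\Sigma)$ such that
\[
\|x\|_S+\|z\|_S-d_S(x,z)
\]
is constant on each product of two parts that contains a $K$-opposite pair.
\end{mainthm}

\subsection{Strategy of proof}
An invariant function with the property in Theorem \ref{ThmC} will be said to have \emph{finite type}. A subset is \emph{recognizable} if its indicator function has finite type. The proof has four steps.

First, we show that the condition that a curve contains a given arc of a subsurface is recognizable, and that recognizable sets are closed under products. The second fact is modelled on Levi's lemma and Fliess's theorem for partially commutative monoids \cite{DR95}, and on Benois's theorem for free groups \cite{Ben69}.

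Second, we construct a proper invariant metric $D$ of finite type. It is a version of the distance formula organized by the coloring of subsurfaces of Bestvina--Bromberg--Fujiwara, and it is inspired by their quasi-trees of curve graphs \cite{BBF15}. The finite-state treatment of twisting has a precedent in the work of Neumann--Reeves on central extensions \cite{NR97}.

Third, we realize $D$, up to an additive error, by a locally finite graph whose metric has finite type. The graph is built from restrictions of distance functions to cones. Lang \cite{Lan13} used finitely many cone types in a similar way to prove local finiteness of injective hulls.

Finally, we merge the orbits of vertices one at a time, by identifying the ends of long small cancellation segments in pseudo-Anosov directions. These identifications preserve finite type. When only one orbit remains, the graph is a Cayley graph.

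\subsection{Organization of the paper}
Section \ref{SecPrelim} recalls subsurface projections and defines finite type. Sections \ref{SecRec}, \ref{SecMetric}, \ref{SecGraph} and \ref{SecCayley} carry out the four steps and prove Theorem \ref{ThmC}. Section \ref{SecProofs} deduces Theorems \ref{ThmA} and \ref{ThmB}.

\section{Preliminaries}\label{SecPrelim}

\subsection{Conventions and subsurface projections}
Let $E<\Mod(\Sigma)$ be the finite kernel of the action on curves, and put $G=\Mod(\Sigma)/E$. A finite normal subgroup commutes with a power of each Dehn twist and therefore fixes every curve. Hence $G$ has no nontrivial finite normal subgroup. We work in $G$ until the end of Section \ref{SecCayley}, and fix an auxiliary word metric $d$ on it.

Curves are essential, simple and non-peripheral. A \emph{domain} is a connected essential subsurface other than a pair of pants. Annuli and $\Sigma$ are domains, and the boundary of an annulus means its core curve. We write $\C(Y)$ for the curve graph of $Y$ and $\pi_Y$ for subsurface projection. A set of curves \emph{cuts} $Y$ if its projection is nonempty. Distinct domains are \emph{disjoint} if neither is cut by the boundary of the other. In particular, a boundary annulus of $Y$ is disjoint from $Y$ and is not regarded as contained in $Y$. For $V\ne Y$, either the two domains are disjoint, or $V\subsetneq Y$, or $\partial Y$ cuts $V$.

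Fix a finite set $\mu$ of curves that cuts every domain. A \emph{system} is either a multicurve or an element $g\in G$, which stands for $g\mu$. For systems cutting $Y$, put
\[
d_Y(\sigma,\sigma')=\diam\bigl(\pi_Y(\sigma)\cup\pi_Y(\sigma')\bigr),
\]
and let $[\sigma,\sigma']_Y$ denote any geodesic joining their projections. We use the following standard facts, in which $\theta$ is a sufficiently large constant.

\begin{enumerate}
\item[(F1)] \cite{MM99,MM00} The graphs $\C(Y)$ are uniformly hyperbolic. The distance $d_Y$ between two curves is bounded in terms of their intersection number, so the maps $\pi_Y$ are uniformly coarsely Lipschitz on $G$. The graph of the annulus about $\alpha$ is isometric to $\Z$ up to an additive error, and the twist $T_\alpha^n$ translates it by $n+O(1)$. A multitwist moves the projection to a domain disjoint from its annuli by a bounded amount.

\item[(F2)] \cite{MM00} For each $K$, only finitely many $g$ satisfy $d_Y(1,g)\le K$ for all $Y$. For each $g$, only finitely many $Y$ satisfy $d_Y(1,g)\ge\theta$.

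\item[(F3)] \cite{Beh06,MM00} Let $\sigma,\sigma'$ cut both $Y$ and $V$. If $\partial Y$ and $\partial V$ intersect, then
\[
\min\{d_Y(\sigma,\partial V),\,d_V(\sigma,\partial Y)\}\le\theta .
\]
If $\partial Y$ cuts $V$ and $d_Y(\sigma,\sigma')\ge3\theta$, then $\pi_V(\partial Y)$ is within $\theta$ of $[\sigma,\sigma']_V$. The second assertion combines the first with the bounded geodesic image theorem.

\item[(F4)] \cite{BM08,BKMM12} For every multicurve $\sigma$ there is $\hat\sigma\in G$ such that $\hat\sigma^{-1}\sigma$ belongs to a fixed finite set, and $d_V(1,\hat\sigma)\le\theta$ for all $V$ not cut by $\sigma$. For every non-annular domain $W$ and $u\in G$, there is a mapping class $a$ supported on $W$ with $d_V(a,u)\le\theta$ for all $V\subseteq W$.
\end{enumerate}

For $g\in G$ we set $\hat g=g$. Call a multicurve $\sigma$ \emph{$K$-short} if $d_V(1,\sigma)\le K$ for all $V$ that it cuts. By (F2) and (F4), there are finitely many $K$-short multicurves.

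\subsection{Aligned triples}
For a distance function $\delta$, put
\[
e_\delta(x,y,z)=\delta(x,y)+\delta(y,z)-\delta(x,z)\ge0 .
\]
We will often use the elementary relations
\begin{align}
e_\delta(x,p,z)+e_\delta(p,y,z)&=e_\delta(x,p,y)+e_\delta(x,y,z),\label{eq:cocycle}\\
2\delta(y,m)&\le e_\delta(x,y,z)+e_\delta(y,m,x)+e_\delta(y,m,z).\label{eq:median}
\end{align}
Write $e_Y$ for $e_{d_Y}$. A triple of systems is \emph{$K$-aligned} if $e_Y\le K$ on it for every $Y$ cut by all three. Systems $\sigma,\sigma'$ are \emph{$K$-opposite} if $(\sigma,1,\sigma')$ is $K$-aligned. When the words aligned, opposite, close or bounded occur without a constant, the constant depends only on the data already fixed. For example, if $\sigma,\sigma'$ are opposite, then so are $\hat\sigma,\hat\sigma'$.

There is a constant $K_0$ for which the following hold.
\begin{enumerate}
\item[(F5)] \cite{MM00} Any $x,z\in G$ are joined by an edge path in $(G,d)$, called a \emph{hierarchy path}, such that $(x,y,z)$ is $K_0$-aligned for each of its vertices $y$.

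\item[(F6)] \cite[Sections 5 and 6]{BHS19} For every nonempty $A\subseteq G$ and $x\in G$ there is $q\in G$, called a \emph{gate of $x$ on $A$}, with two properties. The triple $(x,q,a)$ is $K_0$-aligned for all $a\in A$. For each $Y$ there are $a,a'\in A$ with $e_Y(a,q,a')\le K_0$.
\end{enumerate}
The point $q$ is the gate on the hierarchical hull of $A$ and need not belong to $A$. A gate of $y$ on $\{x,z\}$ is a \emph{median} of $x,y,z$. By \eqref{eq:median} and (F2), the middle point of an aligned triple is close to the median. Thinness of triangles in the graphs $\C(Y)$ gives the following, for any gate $q$ on $A$:
\begin{equation}\label{eq:shadow}
\text{if $(x,p,a)$ is $K$-aligned for all $a\in A$, then $(x,p,q)$ is aligned.}
\end{equation}

\subsection{Finite rank and finite type}
A function $\Phi$ on a subset $\mathcal D\subseteq A\times B$ has \emph{finite rank} if the elements of $A$ and $B$ can be assigned finitely many \emph{types} so that, on $\mathcal D$, the value $\Phi(a,b)$ is determined by the types of $a$ and $b$.

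\begin{lem}\label{lem:min}
Suppose that each $a\in A$ has a set of options $s$ with integer costs $c(a,s)$, and likewise each $b\in B$. Assume that all costs have a common lower bound. Let $\Delta\bigl((a,s),(b,t)\bigr)\in\Z\cup\{\infty\}$ be defined for $(a,b)\in\mathcal D$ and have finite rank. If
\[
\Phi(a,b)=\min_{s,t}\bigl\{c(a,s)+c(b,t)+\Delta\bigl((a,s),(b,t)\bigr)\bigr\}
\]
is bounded above on $\mathcal D$, then $\Phi$ has finite rank.
\end{lem}
\begin{proof}
Since $\Delta$ takes finitely many values, options whose cost exceeds some constant never realize the minimum. Assign to $a$ the set of pairs (cost, type) of its remaining options, and do the same for $b$.
\end{proof}

\begin{defn}
A left-invariant function $F:G\times G\to\Z$ has \emph{finite type} if for every $K$ there is a finite partition of $G$ such that the \emph{defect}
\[
F(x,1)+F(1,z)-F(x,z)
\]
is constant on each product of two parts that contains a $K$-opposite pair. A subset $Z\subseteq G$ is \emph{recognizable} if $(x,z)\mapsto \mathbf 1_Z(x^{-1}z)$ has finite type.
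\end{defn}

For bounded $F$, it is equivalent to require that $F$ itself be constant on these products. Finite type is preserved by sums, by differences, and by replacing $F(x,z)$ with $F(xg,zg')$. Recognizable sets are closed under Boolean operations, inversion, and left and right translation. If $F$ is bounded and has finite type, the level sets of $F(1,\cdot)$ are recognizable.

\begin{lem}\label{lem:upgrade}
There is $K_1\ge K_0$ with the following property. Let $F:G\times G\to\Z$ be invariant and coarsely Lipschitz. If its defect has finite rank on the set of $K_1$-opposite pairs, then $F$ has finite type.
\end{lem}
\begin{proof}
By (F2), choose $R$ so that every $m$ with $d(1,m)=R$ has $d_Y(1,m)>3K_0$ for some $Y$. Let $\tau(x)$ be the set of such $m$ for which $(1,m,x)$ is $2K_0$-aligned. If $x,z$ are $K_0$-opposite, then $\tau(x)\cap\tau(z)=\emptyset$ by \eqref{eq:median}. Conversely, if $\tau(x)\cap\tau(z)=\emptyset$, then a median of $x,1,z$ is within $R$ of $1$. Otherwise a hierarchy path from $1$ to the median would meet both sets, by \eqref{eq:cocycle}. Hence $x,z$ are $K_1$-opposite for a constant $K_1$ independent of $F$.

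Partition $G$ by $\tau$ and by the types in the hypothesis. This gives the required partition for $K=K_0$. For general $K$, the medians of $x,1,z$ for $K$-opposite pairs lie in a finite set $M$. Partition $G$ by recording, for each $m\in M$, the part containing $m^{-1}x$ and the bounded numbers $F(x,m)-F(x,1)$ and $F(m,x)-F(1,x)$. This partition works because $F$ is invariant.
\end{proof}

\begin{lem}\label{lem:metric}
Let $D$ be a proper invariant integer-valued metric on $G$ of finite type.
\begin{enumerate}
\item The function $e_D$ is bounded on $K$-aligned triples. Conversely, triples with $e_D\le K$ are uniformly aligned.
\item For each $K$, there is a finite partition of $G$ into recognizable sets such that $\min\{K,e_D(x,1,z)\}$ depends only on the parts containing $x$ and $z$.
\end{enumerate}
\end{lem}
\begin{proof}
The first assertion of (1) is immediate. Applying it to a median $m$ of $x,y,z$ gives $e_D(x,y,z)\ge2D(y,m)-O(1)$, which proves the converse.

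By (1) and finite type, the symmetric matrix $\min\{K,e_D(x,1,z)\}$ has finitely many distinct rows. Partition $G$ by rows and choose a representative $z_j$ of each part. The part containing $x$ is determined by the bounded numbers $D(1,x)-D(z_j,x)$, whose level sets are recognizable.
\end{proof}

\section{Recognizable subsets of the mapping class group}\label{SecRec}

\subsection{Stabilizers and crossing conditions}

\begin{lem}\label{lem:stab}
Finite sets are recognizable. So are finite-index subgroups of $G$ and of stabilizers of multicurves.
\end{lem}
\begin{proof}
Let $x,z$ be $K_1$-opposite. If $x^{-1}z$ lies in a given finite set, then $x$ and $z$ lie in a finite set by (F2). Let $H$ have finite index in $\Stab(\sigma)$, where $\sigma$ may be empty. If $xH=zH$, then $x\sigma=z\sigma$ is uniformly short, so this coset belongs to a finite list. In both cases membership of $x^{-1}z$ has finite rank, and Lemma \ref{lem:upgrade} applies.
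\end{proof}

Fix a complete hyperbolic metric of finite area on $\Sigma$, and represent curves by geodesics. A \emph{lift} of a curve is a component of its preimage in $\mathbb H^2$.

\begin{prop}\label{prop:cross}
Let $k,k'$ be disjoint lifts of curves, and let $\gamma_0$ be a curve. Then
\[
Z=\{g\in G:\ \text{some lift of $g\gamma_0$ crosses both $k$ and $k'$}\}
\]
is recognizable.
\end{prop}

We first show that crossing $k$ and $k'$ is a stable condition for lifts of simple curves.

\begin{lem}\label{lem:stable}
There is $m=m(k,k')$ with the following property. Let $\ell$ be a geodesic crossing $k$ and $k'$. Let $(r_j)_{j\in\Z}$ be pairwise disjoint lifts of curves of $\mu$, crossed by $\ell$ in this order. Then there are $m$ consecutive lifts $r_j$ such that every lift of a curve that crosses all of them also crosses $k$ and $k'$.
\end{lem}
\begin{proof}
Let $I,I'$ be the disjoint open arcs at infinity cut off by $k,k'$. Their closures are disjoint. Use the visual metric from a point $o$. We claim that for small $\epsilon$, any lift $\ell'$ of a curve whose endpoints $\xi,\xi'$ are within $\epsilon$ of $I,I'$ crosses $k$ and $k'$. Suppose that $\xi\notin I$. Distinct lifts of closed geodesics share no endpoint, so $\xi,\xi'$ lie outside $\bar I$. Here $\xi$ is very close to an endpoint of $k$, while $\xi'$ stays away from both endpoints. A generator of the stabilizer of $k$ in $\pi_1(\Sigma)$ then carries $\ell'$ to a geodesic crossing $\ell'$, contrary to simplicity. The same argument applies to $\xi'$.

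Every geodesic crossing $k$ and $k'$ meets a fixed ball about $o$. Choose a larger ball $B$ so that half-planes disjoint from $B$ have visual diameter less than $\epsilon$. Only finitely many lifts of $\mu$, say $m_0$, meet $B$. Pick a point of $\ell\cap B$ and take the nearest $m_0+1$ lifts $r_j$ on each side of it. On each side one of them misses $B$. A geodesic crossing those two has its endpoints within $\epsilon$ of the endpoints of $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
We claim that there is $\delta>0$ with the following property. If $z,z'$ are $K_1$-opposite to $x$, the geodesics $z\gamma_0$ and $z'\gamma_0$ are $\delta$-close in the Hausdorff metric, and $x^{-1}z\in Z$, then $x^{-1}z'\in Z$.

This suffices. Partition the set of curves into finitely many sets of Hausdorff diameter less than $\delta$. Let the type of $z$ be the part containing $z\gamma_0$. Let the type of $x$ be the set of types of all $K_1$-opposite $z$ with $x^{-1}z\in Z$. Then apply Lemma \ref{lem:upgrade}.

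Suppose that $x_n,z_n,z_n'$ are counterexamples with $\delta\to0$. After passing to a subsequence, $\gamma_n=z_n\gamma_0$ and $\gamma_n'=z'_n\gamma_0$ converge to a compact geodesic lamination $\Lambda$. Since $\gamma_n\ne\gamma_n'$, this lamination is not a single closed geodesic.

\smallskip\noindent\textbf{Step 1: removing twisting.}
We arrange that $d_\alpha(1,x_n)$ is bounded for every closed leaf $\alpha$ of $\Lambda$. We may assume that each of these finitely many sequences is bounded or tends to infinity. The curves $\gamma_n,\gamma_n'$ cross every closed leaf $\alpha$, at angles tending to zero, so their projections to $\C(\alpha)$ diverge. If $d_\alpha(1,x_n)\to\infty$, oppositeness shows that they twist in the direction opposite to $x_n$.

Choose multitwists $t_n$ about these leaves so that $d_\alpha(1,t_nx_n)$ is bounded for every closed leaf. Then $t_n\gamma_n$ is represented by a broken geodesic, obtained by inserting turns around $\alpha$ at each crossing, in the direction in which $\gamma_n$ is already winding. Its pieces have length bounded below and its bending angles tend to zero. Hence $t_n\gamma_n\to\Lambda$, and likewise $t_n\gamma_n'\to\Lambda$. Replace $x_n,\gamma_n,\gamma_n'$ by their images under $t_n$. This does not change $x_n^{-1}\gamma_n$ or $x_n^{-1}\gamma_n'$. It also does not change the projections to the domain filled by a non-closed minimal sublamination of $\Lambda$.

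\smallskip\noindent\textbf{Step 2: transversality.}
Pass to a subsequence along which each curve of $x_n\mu$ converges. We show that every minimal sublamination $\lambda\subseteq\Lambda$ is crossed transversely by one of these limits. If $\lambda$ is closed, this follows from Step 1. Otherwise $\lambda$ fills a non-annular domain $V$. Some curve $\beta_n$ of $x_n\mu$ cuts $V$ and therefore meets $\lambda$. If the limit of $\beta_n$ does not cross $\lambda$ transversely, it contains $\lambda$. Then $\pi_V(\beta_n)$ converges to the point $\lambda\in\partial\C(V)$. Indeed, a curve of $\pi_V(\beta_n)$ meets each component of $\beta_n\cap V$ boundedly often, so no limit of these curves is transverse to $\lambda$, and the description of $\partial\C(V)$ in \cite{Kla22,Ham06} applies. For the same reason $\pi_V(\gamma_n)\to\lambda$. This contradicts the boundedness of $e_V(x_n,1,\gamma_n)$.

Every leaf of $\Lambda$ accumulates on a minimal sublamination. By compactness, there are $R,\vartheta>0$ such that, for large $n$, each segment of $\gamma_n$ of length $R$ crosses $x_n\mu$ at an angle at least $\vartheta$.

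\smallskip\noindent\textbf{Step 3: conclusion.}
Choose a lift $\tilde x_n$ of a homeomorphism representing $x_n$. It acts on geodesics through the circle at infinity and preserves crossing. Some lift $\ell$ of $\gamma_n$ crosses $\tilde x_nk$ and $\tilde x_nk'$. By Step 2, $\ell$ crosses a bi-infinite sequence of lifts of $x_n\mu$ at angles at least $\vartheta$, with uniformly bounded gaps. By spacing the crossings far enough apart, we make these lifts pairwise disjoint. Since $\gamma_n$ and $\gamma_n'$ have the same limit, for large $n$ any $m$ consecutive ones are crossed by a single lift of $\gamma_n'$. Apply $\tilde x_n^{-1}$ and Lemma \ref{lem:stable}. We obtain a lift of $x_n^{-1}\gamma_n'$ crossing $k$ and $k'$, a contradiction.
\end{proof}

\subsection{Coarse rectangles}
The next lemma turns a coarse rectangle with vertices $1,u,h,v$ into an exact commutation relation.

\begin{lem}\label{lem:rect}
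For every $K$ there are a constant $R$ and finitely many pairs $(H,H')$ of commuting subgroups of $G$ with the following property. Let $u,v,h\in G$, and suppose that every domain $V$ satisfies
\begin{equation}\label{eq:rect}
d_V(1,v),\ d_V(u,h)\le K\qquad\text{or}\qquad d_V(1,u),\ d_V(v,h)\le K .
\end{equation}
Then for one of these pairs there are $a\in H$ and $b\in H'$ such that $d(a,u)$, $d(b,v)$ and $d(ab,h)$ are at most $R$.
\end{lem}
\begin{proof}
Fix $A$ much larger than $K+\theta$, and consider the finite sets
\[
\mathcal U=\{U:d_U(1,u)\ge A\},\qquad \mathcal V=\{V:d_V(1,v)\ge A\}.
\]
Let $U\in\mathcal U$ and $V\in\mathcal V$. They are distinct by \eqref{eq:rect}, and both $d_V(1,v)$ and $d_V(u,h)$ are large. If $\partial V$ cut $U$, then by (F3) its projection would be close to both $[1,v]_U$ and $[u,h]_U$. These segments have length at most $K$, so this contradicts $d_U(1,u)\ge A$. By symmetry, $U$ and $V$ are disjoint.

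Join two members of $\mathcal U$ if they are not disjoint. Each connected class fills a domain. Call these domains $W_1,\dots,W_s$. They are pairwise disjoint, and we let $\sigma$ be the union of their boundaries. Suppose that $\partial W_i$ cuts a domain $V$. Then $V\notin\mathcal U$, and some $U\in\mathcal U$ contained in $W_i$ is not disjoint from $V$. Since $V\not\subseteq U$, the boundary $\partial U$ cuts $V$. By (F3), its projection is close to $[1,u]_V$, which has length less than $A$. As $\partial U$ and $\sigma$ do not intersect, $d_V(1,\sigma)$ is bounded. So $\sigma$ is uniformly short, and there are finitely many possibilities for $\{W_i\}$.

Let $H$ be generated by the mapping classes supported on the $W_i$. It contains the twists about $\sigma$. Use (F4) on each non-annular $W_i$, multiply the resulting elements, and correct by a multitwist about $\sigma$. This gives $a\in H$ such that $d_V(a,u)$ is bounded when $V$ is contained in some $W_i$ or is an annulus about $\sigma$. Any other $V$ satisfies $d_V(1,u)<A$. It is also cut by a member of a finite set of curves fixed by $H$, namely $\sigma$ together with markings of the remaining components of $\Sigma\setminus\sigma$. Thus $d_V(1,a)$ is bounded. By (F2), $a$ is close to $u$.

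Construct $H'$ and $b$ from $\mathcal V$ in the same way. The groups $H,H'$ have disjoint supports, so they commute. Since $a$ fixes each member of $\mathcal V$, for $V\notin\mathcal V$ we have $a^{-1}V\notin\mathcal V$. Hence $d_V(a,ab)=d_{a^{-1}V}(1,b)$ is bounded. For such $V$, the distance $d_V(u,h)$ is bounded by \eqref{eq:rect}, so $d_V(ab,h)$ is bounded. The same holds for $V\notin\mathcal U$, using $ab=ba$. These two cases cover all domains, and (F2) finishes the proof.
\end{proof}

\subsection{Closure under products}

\begin{prop}\label{prop:exists}
Let $Z_1,\dots,Z_k,Z'_1,\dots,Z'_l$ be recognizable, and fix $K$. Consider the pairs of tuples $\mathbf x\in G^k$, $\mathbf z\in G^l$ for which every $x_i$ is $K$-opposite to every $z_j$. On this set, the truth value of the following statement has finite rank:
\begin{equation}\label{eq:exists}
\text{there is $h\in G$ with $x_i^{-1}h\in Z_i$ and $z_j^{-1}h\in Z'_j$ for all $i,j$.}
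\end{equation}
\end{prop}
\begin{proof}
Suppose that $h$ satisfies \eqref{eq:exists}, and let $q$ be a gate of $h$ on $\{1\}\cup\mathbf x\cup\mathbf z$. Then $q^{-1}h$ is $K_0$-opposite to all $q^{-1}x_i$ and $q^{-1}z_j$. By recognizability, we can replace $q^{-1}h$ by a fixed representative of its part in a finite partition. So we may assume that $h$ is close to $q$.

Let $u$ and $v$ be gates of $h$ on $\{1\}\cup\mathbf x$ and on $\{1\}\cup\mathbf z$. For each $V$, the projection of $h$ is close to some $[1,x_i]_V$ or some $[1,z_j]_V$. In the first case, $d_V(u,h)$ is bounded by \eqref{eq:median}. Moreover, the projection of $v$ is then close both to $[1,x_i]_V$ and to some $[1,z_j]_V$, so $d_V(1,v)$ is bounded. The second case is symmetric. Thus Lemma \ref{lem:rect} applies and gives
\[
h=abr=bar,\qquad a\in H,\quad b\in H',
\]
where $(H,H')$ and $r$ belong to finite lists. The triples $(x_i,a,h)$ and $(z_j,b,h)$ are aligned. That is, for a uniform $K'$, the pairs $(a^{-1}x_i,br)$ and $(b^{-1}z_j,ar)$ are $K'$-opposite.

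Choose one partition that witnesses recognizability of all the given sets for $K'$, and write $[g]$ for the part containing $g$. Define the type of $\mathbf x$ to be the set of all tuples
\[
\bigl(H,H',r,[ar],[a^{-1}x_1],\dots,[a^{-1}x_k]\bigr),
\]
with $(H,H')$ and $r$ in the finite lists and $a\in H$. Define the type of $\mathbf z$ in the same way, using $b\in H'$. If $\mathbf x',\mathbf z'$ have the same types as $\mathbf x,\mathbf z$, choose $a'\in H$ and $b'\in H'$ giving the same tuples as $a$ and $b$. Then $h'=a'b'r=b'a'r$ satisfies
\[
x_i'^{-1}h'=(a'^{-1}x_i')^{-1}(b'r)\in Z_i,\qquad z_j'^{-1}h'=(b'^{-1}z_j')^{-1}(a'r)\in Z_j' .\qedhere
\]
\end{proof}

Taking $k=l=1$ and applying Lemma \ref{lem:upgrade}, we obtain the following.

\begin{cor}\label{cor:product}
The product of two recognizable subsets of $G$ is recognizable.
\end{cor}

\section{An invariant metric of finite type}\label{SecMetric}

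The goal of this section is the following result.

\begin{thm}\label{thm:D}
The group $G$ carries a proper left-invariant integer-valued metric $D$ of finite type.
\end{thm}

\subsection{Distances in a single domain}
We replace $d_Y$ by a nearby function $w_Y$. If $Y$ is not an annulus, let $w_Y(\sigma,\sigma')$ be the least distance in $\C(Y)$ between a vertex of $\pi_Y(\sigma)$ and a vertex of $\pi_Y(\sigma')$.

To treat annuli, fix a representative $\alpha_0$ of each orbit of curves. Choose a lift $\tilde\alpha_0$, a generator $t$ of its stabilizer in $\pi_1(\Sigma)$, and a lift $k$ of another curve that crosses $\tilde\alpha_0$. For a large integer $M$, let $\mathcal B$ be the set of curves that cross $\alpha_0$ and have no lift crossing both $k$ and $t^Mk$. A geodesic disjoint from $\tilde\alpha_0$ that crosses both would cross its own $t$-translate. So $\mathcal B$ consists of the curves crossing $\alpha_0$ whose essential arcs in the annular cover meet the image of $k$ at most $M$ times. It has bounded projection to $\C(\alpha_0)$. For $M$ large, every curve crossing $\alpha_0$ is carried into $\mathcal B$ by a power of $T_{\alpha_0}$.

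For $\alpha$ in the orbit of $\alpha_0$, write $\sigma\sim_\alpha\sigma'$ if there is $h\in G$ with $h\alpha_0=\alpha$ such that $h^{-1}\sigma$ and $h^{-1}\sigma'$ each contain a curve of $\mathcal B$. Define
\[
w_\alpha(\sigma,\sigma')=\min\{|n|:\ T_\alpha^n\sigma\sim_\alpha\sigma'\}.
\]
In all cases $w_Y$ is symmetric and $G$-equivariant, and $|w_Y-d_Y|$ is uniformly bounded. In the next two lemmas, $\sigma$ and $\sigma'$ always cut $Y$.

\begin{lem}\label{lem:wbounded}
Fix $K$. Consider the pairs $\bigl((\sigma,Y),\sigma'\bigr)$ such that $\sigma$ and $\partial Y$ are $K$-opposite to $\sigma'$, and $d_Y(\sigma,\sigma')\le K$. On this set, $w_Y(\sigma,\sigma')$ has finite rank.
\end{lem}
\begin{proof}
Write $\sigma=\hat\sigma\kappa$ and $\sigma'=\hat\sigma'\kappa'$. Similarly write $Y=\hat YY_0$, where $Y_0$ is an orbit representative and $\hat Y$ is close to the element given by (F4) for $\partial Y$. There are finitely many possibilities for $\kappa,\kappa',Y_0$, so we may fix them. Both $\hat\sigma$ and $\hat Y$ are opposite to $\hat\sigma'$. Since $w_Y(\sigma,\sigma')$ is bounded, by Proposition \ref{prop:exists} it suffices to express each condition $w_Y(\sigma,\sigma')\le n$ as a finite disjunction of statements
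\[
\text{there is $h$ with}\quad h^{-1}\hat Y\in\Stab(Y_0),\quad h^{-1}\hat\sigma\in Z,\quad h^{-1}\hat\sigma'\in Z',
\]
with $Z,Z'$ recognizable.

Suppose that $Y_0$ is the annulus about $\alpha_0$. Let $Z_\kappa$ be the set of $g$ such that $g\kappa$ contains a curve of $\mathcal B$. For a curve $\gamma_0$, the set of $g$ with $i(g\gamma_0,\alpha_0)=0$ is a finite union of double cosets of curve stabilizers. Hence $Z_\kappa$ is recognizable by Lemma \ref{lem:stab}, Proposition \ref{prop:cross} and Corollary \ref{cor:product}. Take $Z=Z_\kappa$ and $Z'=\bigcup_{|j|\le n}T_{\alpha_0}^jZ_{\kappa'}$.

Suppose that $Y_0$ is not an annulus. Put $H=\Stab(Y_0)$, and let $\beta,\beta'$ range over representatives of the $H$-orbits of vertices of $\C(Y_0)$. An essential arc of $Y_0$ determines a pair of boundary lifts of a component of the preimage of $Y_0$. A curve meets $Y_0$ in an arc of this class exactly when one of its lifts crosses this pair. The arcs whose surgery produces $\beta$ form finitely many orbits under $\Stab_H(\beta)$. The same three results therefore show that
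\[
Z_{\kappa,\beta}=\{g:\beta\in\pi_{Y_0}(g\kappa)\}
\]
is recognizable. Since $H$ has finitely many orbits of edges in $\C(Y_0)$, the set $B_{\beta,\beta'}$ of $h\in H$ with $h\beta'$ within distance $n$ of $\beta$ is a finite union of products of cosets of vertex stabilizers. It is therefore recognizable. Take the disjunction over $\beta$, with $Z=Z_{\kappa,\beta}$ and $Z'=\bigcup_{\beta'}B_{\beta,\beta'}Z_{\kappa',\beta'}$.
\end{proof}

\begin{lem}\label{lem:w}
Fix $K$.
\begin{enumerate}
\item The function $w_Y(\sigma,\sigma')-w_Y(\sigma,1)$ has finite rank on the pairs $\bigl((\sigma,Y),\sigma'\bigr)$ such that $\sigma$ and $\partial Y$ are $K$-opposite to $\sigma'$, and $d_Y(1,\sigma')\le K$.
\item For each fixed $Y$, the function $w_Y(\sigma,\sigma')-w_Y(\sigma,1)-w_Y(1,\sigma')$ has finite rank on $K$-opposite pairs $(\sigma,\sigma')$.
\end{enumerate}
\end{lem}
\begin{proof}
Assume for now only that $\sigma$ and $\partial Y$ are $K$-opposite to $\sigma'$. Choose $R\gg c\gg K+\theta$. We associate to $(\sigma,Y)$ a set of systems $b$, called \emph{truncations}, with offsets $n(b)$.
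\begin{itemize}
\item If $d_Y(\sigma,1)\le R$, take only $b=\sigma$, with $n(b)=0$.
\item Otherwise, if $Y$ is not an annulus, take all curves $b\in\C(Y)$ with $|d_Y(b,1)-R|\le c$ and $e_Y(\sigma,b,1)\le c$. Put $n(b)=w_Y(\sigma,b)$.
\item Otherwise, $Y$ is the annulus about a curve $\alpha$. Take one system $b=T_\alpha^j\sigma$ satisfying the same two inequalities, obtained by twisting towards $\pi_Y(1)$. Put $n(b)=|j|$.
\end{itemize}
In each case $n(b)-w_Y(\sigma,1)$ is bounded, and
\begin{equation}\label{eq:trunc}
w_Y(\sigma,\sigma')=\min_b\ \{n(b)+w_Y(b,\sigma')\}.
\end{equation}
In the second case this holds because a geodesic realizing $w_Y(\sigma,\sigma')$ passes close to $\pi_Y(1)$, and hence through a truncation. In the third case, all exponents $n$ with $T_\alpha^nb\sim_\alpha\sigma'$ twist in the same direction as $j$, and the exponents for $\sigma$ are exactly the numbers $n+j$.

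We claim that every truncation $b$ is opposite to $\sigma'$. We may assume $d_Y(\sigma,1)>R$. Let $V$ be cut by $b$ and $\sigma'$. The case $V=Y$ follows from \eqref{eq:cocycle}, and three cases remain.
\begin{itemize}
\item If $V$ is disjoint from $Y$, then $Y$ is an annulus and $d_V(b,\sigma)$ is bounded by (F1).
\item If $\partial Y$ cuts $V$, then $e_V(b,\partial Y,\sigma')$ is bounded by (F3), because $d_Y(b,\sigma')$ is large. Since $e_V(\partial Y,1,\sigma')\le K$, equation \eqref{eq:cocycle} bounds $e_V(b,1,\sigma')$.
\item If $V\subsetneq Y$, we may assume $d_V(1,\sigma')\ge3\theta$. Then $\pi_Y(\partial V)$ is close to $[1,\sigma']_Y$ and hence far from $[\sigma,b]_Y$. So $\sigma$ cuts $V$, and $d_V(\sigma,b)<3\theta$ by (F3).
\end{itemize}
This proves the claim.

Assertion (1) now follows from \eqref{eq:trunc} and Lemmas \ref{lem:wbounded} and \ref{lem:min}. In (2), the fixed multicurve $\partial Y$ is uniformly opposite to every system. We truncate $\sigma$, then truncate $\sigma'$ using larger constants, and apply the same two lemmas.
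\end{proof}

\subsection{Summing over a color}
By \cite[Proposition 5.8]{BBF15}, the domains can be divided into finitely many classes, each invariant under a finite-index subgroup, so that distinct domains in one class have intersecting boundaries. Passing to the orbits of a normal subgroup of finite index, we may assume that $G$ permutes the classes. We call them \emph{colors}.

Fix a color $\Y$ and $A\ge 10\theta+K_1$ large. For $x,z\in G$, let
\[
\Y(x,z)=\{Y\in\Y:d_Y(x,z)\ge A\}.
\]
By (F3), this finite set has the usual total time order, in which $Y<Y'$ means
\begin{equation}\label{eq:order}
d_{Y'}(x,\partial Y)\le\theta\qquad\text{and}\qquad d_Y(\partial Y',z)\le\theta .
\end{equation}
For distinct $Y,Y'\in\Y(x,z)$, either inequality implies the other. For a subset $P=\{Y_1<\dots<Y_k\}$, put
\[
v_{x,z}(P)=\sum_{i=1}^k\bigl(w_{Y_i}(\sigma_{i-1},\sigma_{i+1})-L\bigr),
\qquad \sigma_0=x,\quad \sigma_i=\partial Y_i,\quad\sigma_{k+1}=z.
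\]
By \eqref{eq:order}, each $w_{Y_i}(\sigma_{i-1},\sigma_{i+1})$ is within a uniform constant $c$ of $d_{Y_i}(x,z)$. We take $L$ to be an integer greater than $5A+5c$, and define
\[
D_\Y(x,z)=\max_{P\subseteq\Y(x,z)}v_{x,z}(P)\ \ge0 .
\]
Deleting a domain from $P$ changes each neighboring term by at most $2c$. So deleting a domain with $d_Y(x,z)\le5A$ increases the value. Consequently, the maximum is unchanged if $\Y(x,z)$ is replaced by any subset containing all its domains with $d_Y(x,z)>5A$.

\begin{lem}\label{lem:color}
The defect of $D_\Y$ has finite rank on $K_1$-opposite pairs.
\end{lem}
\begin{proof}
Let $x,z$ be $K_1$-opposite, and put
\[
\mathcal P=\{Y\in\Y:d_Y(x,1)\ge2A\},\qquad\mathcal Q=\{Y\in\Y:d_Y(1,z)\ge2A\}.
\]
By the preceding observation, $D_\Y(x,1)$, $D_\Y(1,z)$ and $D_\Y(x,z)$ can be computed using subsets of $\mathcal P$, $\mathcal Q$ and $\mathcal P\cup\mathcal Q$, respectively. The orders agree by \eqref{eq:order}. If $Y\in\mathcal P$ and $Y'\in\mathcal Q$ are distinct, then $Y<Y'$. Otherwise both $d_Y(1,\partial Y')$ and $d_{Y'}(1,\partial Y)$ would exceed $\theta$. Hence $\mathcal P\cap\mathcal Q$ has at most one element, which is last in $\mathcal P$ and first in $\mathcal Q$.

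By (F3), the boundary of a domain in $\mathcal P$ projects close to $[x,1]_V$ in every $V$ that it cuts, and similarly for $\mathcal Q$. So $x$ and the boundaries from $\mathcal P$ are uniformly opposite to $z$ and the boundaries from $\mathcal Q$. In particular, a common domain has uniformly short boundary, and belongs to a fixed finite set $\mathcal N$.

Subsets of $\mathcal P\cup\mathcal Q$ correspond to pairs $P\subseteq\mathcal P$, $Q\subseteq\mathcal Q$ that agree on $\mathcal P\cap\mathcal Q$. Whether they agree, and whether they share a domain, is determined by the intersections of $\mathcal P,P,\mathcal Q,Q$ with $\mathcal N$. For agreeing pairs, consider
\[
\Delta=v_{x,z}(P\cup Q)-v_{x,1}(P)-v_{1,z}(Q).
\]
If $P$ and $Q$ share a domain $Y$, with neighboring systems $\sigma,\sigma'$, then
\[
\Delta=w_Y(\sigma,\sigma')-w_Y(\sigma,1)-w_Y(1,\sigma')+L .
\]
Otherwise, only the last domain of $P$ and the first domain of $Q$ contribute, when they exist. The last domain $Y$ of $P$ contributes $w_Y(\sigma,\sigma')-w_Y(\sigma,1)$, and $d_Y(1,\sigma')\le2A+\theta$ because $Y\notin\mathcal Q$. The other contribution is symmetric. By Lemma \ref{lem:w}, $\Delta$ has finite rank as a function of $\bigl((x,P),(z,Q)\bigr)$. Set $\Delta=-\infty$ on pairs that do not agree.

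The defect of $D_\Y$ is therefore
\[
\min_{P,Q}\ \bigl\{(D_\Y(x,1)-v_{x,1}(P))+(D_\Y(1,z)-v_{1,z}(Q))-\Delta\bigr\}.
\]
To bound it above, take optimal $P$ and $Q$. If they disagree, add the common domain to the set that lacks it, which costs at most $L+4c$. Lemma \ref{lem:min} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $D_0=\sum_\Y D_\Y$. This function is symmetric, nonnegative and $G$-invariant. Taking singletons $P$ gives $D_0\ge d_Y-L-c$ for all $Y$, so $D_0$ is proper by (F2). By Lemma \ref{lem:color}, it is additive up to a constant $c'$ on $K_0$-aligned triples. Using a median, we get
\[
D_0(x,z)\le D_0(x,y)+D_0(y,z)+3c'
\]
for all $x,y,z$. Adding an integer greater than $3c'$ off the diagonal produces a metric $D$. It has finite type by Lemmas \ref{lem:color}, \ref{lem:stab} and \ref{lem:upgrade}.
\end{proof}

\section{Realization by a locally finite graph}\label{SecGraph}

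A \emph{model} is a connected locally finite graph $X$ on which $G$ acts, freely on vertices and with finitely many orbits of vertices. We equip it with an equivariant map from its vertices to $G$, called the \emph{location}. Alignment of vertices, and the values of $D$ on vertices, refer to their locations. The model has \emph{finite type} if $(x,z)\mapsto d_X(xu,zv)$ has finite type for all vertices $u,v$.

\begin{thm}\label{thm:model}
There is a model of finite type.
\end{thm}

Throughout this section, $D$ is the metric of Theorem \ref{thm:D} and $e=e_D$. By Lemma \ref{lem:metric}, we may pass freely between alignment and bounds on $e$.

\subsection{Cones}
Fix $K_*$ so that $e\le K_*$ on $K_0$-aligned triples. For $x\in G$ and $P\subseteq G$, put
\[
O(x,P)=\{z\in G:\ e(x,p,z)\le K_*\text{ for all }p\in P\}.
\]
A \emph{cone} is a pair $(C,\rho)$ such that, for some $(x,P)$, we have $C=O(x,P)\neq\emptyset$ and the function $\rho:C\to\Z$ differs from $D(x,\cdot)$ by a constant. We call $(x,P)$ a \emph{presentation}. An \emph{apex} is one of the finitely many minimizers of $\rho$. A point $y$ is a \emph{$K$-center} of a presentation if
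\[
e(x,p,y)\le K\quad\text{and}\quad e(x,y,z)\le K\qquad\text{for all }p\in P,\ z\in C .
\]

\begin{lem}\label{lem:cones}
For each $K$, up to adding constants to $\rho$, only finitely many cones have a presentation with $K$-center $1$. In particular, every apex is close to every $K$-center. Moreover, there is $K_2$ such that every apex $a$ is a $K_2$-center of every presentation. Hence
\begin{equation}\label{eq:apex}
D(a,z)-K_2\le\rho(z)-\rho(a)\le D(a,z)\qquad(z\in C).
\end{equation}
\end{lem}
\begin{proof}
Let $1$ be a $K$-center. By \eqref{eq:cocycle}, $C$ consists of the points $z$ with $e(x,1,z)\le K$ and
\[
e(x,p,1)+e(x,1,z)-e(p,1,z)\le K_*\qquad(p\in P).
\]
The first inequality implies $e(p,1,z)\le2K$. So $C$ is a union of parts of the partition given by Lemma \ref{lem:metric}(2) for $2K+1$. Up to a constant, $\rho(z)=D(1,z)-e(x,1,z)$, and the last term is bounded and constant on each of these parts. This proves finiteness.

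A gate of $x$ on $C$ is a center with a uniform constant, by (F6) and \eqref{eq:shadow}. Every apex is close to this gate, which gives $K_2$.
\end{proof}

A \emph{subcone} of $(C,\rho)$ is a cone of the form $(C',\rho|_{C'})$ with $C'\subseteq C$.

\begin{lem}\label{lem:interpolate}
Let $C'$ be a subcone of $C$, with apexes $a'$ and $a$, and suppose that $e(a,y,a')\le K$. Then there is a subcone $C''$ with $C'\subseteq C''\subseteq C$ whose apexes are close to $y$.
\end{lem}
\begin{proof}
Let $(x,P)$ be a presentation of $C$. For $z\in C'$, inequality \eqref{eq:apex} for $C'$ says that $e(x,a',z)\le K_2$. Also $e(x,a,a')\le K_2$, and $e(x,p,a)\le K_2$ for $p\in P$. So the broken path $x,p,a,y,a',z$ has length at most $D(x,z)+3K_2+K$. This bounds $e(x,p,y)$ and $e(x,y,z)$.

Let $q$ be a gate of $x$ on $C'\cup\{y\}$. The triple $(x,q,y)$ is aligned, and so is $(x,y,q)$ by \eqref{eq:shadow}. Thus $q$ is close to $y$. Put $C''=O(x,P\cup\{q\})\subseteq C$. It contains $C'$ by the choice of $K_*$. The point $y$ is a center of this presentation with a constant depending only on $K$, so Lemma \ref{lem:cones} applies.
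\end{proof}

Suppose that the minima of $\rho$ on $C$ and on $C'$ differ by a large amount. Choose $y$ on a hierarchy path from $a$ to $a'$, far from both ends. By \eqref{eq:apex}, the minimum on $C''$ lies strictly between the other two. By induction, there is an integer $N$ such that any cone and subcone are joined by a chain of subcones
\begin{equation}\label{eq:chain}
C=C_0\supseteq C_1\supseteq\dots\supseteq C_k=C',\qquad \min_{C_{i+1}}\rho-\min_{C_i}\rho\le N .
\end{equation}

\subsection{A directed graph}
Let $\mathcal A$ be the following directed graph. A vertex is a triple $(C,\rho,a)$, where $(C,\rho)$ is a cone, $a$ is an apex, and $0\le\rho(a)\le N$. Its location is $a$. There is an edge to $(C',\rho',a')$ if $C'\subseteq C$ and $\rho'=\rho|_{C'}-1$. A \emph{walk} will always mean a directed edge path.

\begin{lem}\label{lem:walks}
The graph $\mathcal A$ is locally finite, and $G$ acts freely on its vertices with finitely many orbits. Moreover:
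\begin{enumerate}
\item There is $c_0$ such that a walk of length $n$ from $u$ to $v$ satisfies $|n-D(u,v)|\le c_0$.
\item For all $x,z\in G$, some walk starts at a vertex located at $x$ and ends close to $z$.
\item If there is a walk from $u$ to $v$ and $(u,y,v)$ is $K$-aligned, then some walk from $u$ to $v$ of the same length passes close to $y$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $u=(C,\rho,a)$ and $v=(C',\rho',a')$. For $n\ge1$, we claim that there is a walk of length $n$ from $u$ to $v$ if and only if
\begin{equation}\label{eq:reach}
C'\subseteq C\qquad\text{and}\qquad\rho'=\rho|_{C'}-n .
\end{equation}
Necessity is clear. Conversely, take a chain \eqref{eq:chain}. At time $0<t<n$, use the cone $(C_i,\rho-t)$, where $i$ is least with $\min_{C_i}\rho\ge t$. Its minimum lies in $[0,N]$, so any of its apexes gives a vertex. These vertices form the required walk.

Assertion (1) follows from \eqref{eq:reach} and \eqref{eq:apex}. Together with Lemma \ref{lem:cones}, it gives the finiteness assertions. For (2), start at $(G,D(x,\cdot),x)$. The subcone $O(x,\{z\})$ has center $z$, so its apexes are close to $z$. Apply \eqref{eq:reach}, with $n$ equal to the minimum of $D(x,\cdot)$ on this subcone. If $n=0$, use the trivial walk.

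For (3), take $C''$ from Lemma \ref{lem:interpolate}, with apex $a''$, and put $t=\rho(a'')$. If $0<t<n$, then \eqref{eq:reach} gives a walk through $(C'',\rho-t,a'')$. Otherwise $a''$ is close to $a$ or to $a'$ by \eqref{eq:apex}, and the given walk suffices.
\end{proof}

Consider a free $G$-set with finitely many orbits and a location map. An invariant set $\mathcal R$ of triples $(u,v,n)$, with $u,v$ in this set and $n\in\Z$, is \emph{tight} if two conditions hold. First, the \emph{excess} $n-D(u,v)$ is bounded on $\mathcal R$. Second, for all $u,v$ located at $1$ and all $k$, the \emph{slice}
\[
\{g\in G:\ (u,gv,D(1,g)+k)\in\mathcal R\}
\]
is recognizable. Relations with finitely many orbits are tight. So are finite unions and reverses of tight relations.

\begin{lem}\label{lem:tight}
The set of triples $(u,v,n)$ given by the endpoints and lengths of walks in $\mathcal A$ is tight. If $\mathcal R,\mathcal R'$ are tight and $c$ is a constant, then so is
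\[
\{(u,w,n+n'):\ (u,v,n)\in\mathcal R,\ (v,w,n')\in\mathcal R',\ n+n'\le D(u,w)+c\}.
\]
\end{lem}
\begin{proof}
Let $u,v$ be located at $1$, and let $x,z$ be $K_1$-opposite. By Lemma \ref{lem:walks}(3), a walk from $xu$ to $zv$ can be routed through a vertex $w$ in a fixed finite set, without changing its length. The two parts have lengths $D(x,1)+k_1$ and $D(1,z)+k_2$ with $k_1,k_2$ bounded, and the total excess is $k_1+k_2+e(x,1,z)$. Record the possible pairs $(w,k_1)$ for $x$ and $(w,k_2)$ for $z$, together with types that determine $e(x,1,z)$. Lemma \ref{lem:upgrade} then proves the first assertion.

For the second, let the locations of $u,v,w$ be $1,g,gg'$. The total excess is the sum of the two excesses and $e(g^{-1},1,g')$, so the last term is bounded. By Lemma \ref{lem:metric}(2), each slice is a finite union of products of recognizable sets. Apply Corollary \ref{cor:product}.
\end{proof}

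\subsection{Forgetting the orientation}
Paths in $\mathcal A$ that change direction may create shortcuts. We penalize such changes by passing to a higher block graph. Fix an integer $M$ with $2M\ge c_0+1$. Let $\mathcal W$ be the directed graph whose vertices are the walks of length $2M$ in $\mathcal A$, called \emph{windows}. Each walk of length $2M+1$ gives an edge from its initial window to its terminal window. The location of a window is that of its middle vertex. An undirected path in $\mathcal W$ decomposes into \emph{runs}, which are the maximal subpaths traversed entirely forwards or entirely backwards.

\begin{lem}\label{lem:runs}
There is $c_1$ such that, if an undirected geodesic of $\mathcal W$ from $u$ to $v$ has length $n$ and $s$ runs, then $D(u,v)\le n-s+c_1$.
\end{lem}
\begin{proof}
Let $1\le j\le2M$. If we move $j$ steps forwards, $j$ backwards and $j$ forwards, the final window begins with the last $2M-j+1$ vertices of the initial window. These windows are therefore joined by a walk of length $j$. The same holds with the directions reversed. So in a geodesic, every interior run of length at most $2M$ has a strictly shorter neighbor. Iterating, the run lengths decrease strictly from that run to one end of the geodesic.

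After deleting initial and terminal subpaths of length at most $(2M)^2$, we may thus assume that all runs are longer than $2M$. Remove $M$ steps from both ends of each run. The windows $M$ steps before and $M$ steps after a change of direction have the same middle vertex. Along a run, the middle vertices trace a walk in $\mathcal A$, or its reverse. So, by Lemma \ref{lem:walks}(1), a run of length $l$ contributes at most $l-2M+c_0\le l-1$ to the $D$-distance. The two ends of the geodesic contribute a bounded error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Choose an integer $l$ greater than $c_1+1+\max\{D(x,y):d(x,y)\le1\}$. Forget the orientation of $\mathcal W$. For each ordered pair of distinct windows with locations at $d$-distance at most $1$, join them by a new path of length $l$, called a \emph{bridge}. Give its interior vertices the location of its first window. The resulting graph $X$ is a model.

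By Lemma \ref{lem:walks}(1) and (2), we have $d_X\le D+c_2$ for a constant $c_2$. On the other hand, if a geodesic of $X$ from $u$ to $v$ has $s$ runs in $\mathcal W$ and crosses $b$ bridges, then Lemma \ref{lem:runs} and the choice of $l$ give
\[
D(u,v)\le d_X(u,v)-s-b+O(1).
\]
Hence $d_X-D$ is bounded, and every geodesic is a concatenation of at most $k$ pieces, for a uniform $k$. Each piece is a walk in $\mathcal W$, the reverse of a walk, or a single edge.

A walk in $\mathcal W$ of length $n\ge2M$ amounts to a walk of length $n-2M$ in $\mathcal A$, from the last vertex of the first window to the first vertex of the last window. By Lemma \ref{lem:tight}, walks in $\mathcal W$ therefore define a tight relation. The same lemma shows that we obtain a tight relation from the concatenations of at most $k$ pieces in which every initial concatenation has excess at most $c_2$. These include all geodesics. So $d_X(u,v)-D(u,v)$ is the least excess of a triple $(u,v,n)$ in a tight relation, and its level sets are recognizable. Since $D$ has finite type, so does $X$.
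\end{proof}

\section{From a model to a Cayley graph}\label{SecCayley}

\subsection{Thick subsets}
A subset $\omega\subseteq G$ is \emph{$\lambda$-thick} if any two of its points are joined by a sequence in $\omega$, with steps of $d$-length at most $\lambda$, that projects to a parametrized $\lambda$-quasi-geodesic in $\C(\Sigma)$. Cyclic pseudo-Anosov subgroups are thick \cite{MM99}. So are convex cocompact subgroups, that is, finitely generated subgroups whose orbit maps to $\C(\Sigma)$ are quasi-isometric embeddings. For $x\in G$, let $p_\omega(x)$ be a point of $\omega$ minimizing $d_\Sigma(x,\cdot)$.

\begin{lem}\label{lem:thick}
For every $\lambda$ there is $K$ such that the following hold for all $\lambda$-thick sets $\omega,\omega'$ and all $x,z\in G$.
\begin{enumerate}
\item The triple $(x,p_\omega(x),q)$ is $K$-aligned for every $q\in\omega$.
\item If $d(p_\omega(x),p_\omega(z))\ge K$, then $(x,p_\omega(x),z)$ is $K$-aligned.
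\item Either $p_\omega(x)$ is within $K$ of $p_\omega(\omega')$, or $p_{\omega'}(x)$ is within $K$ of $p_{\omega'}(\omega)$.
\end{enumerate}
\end{lem}
\begin{proof}
The image of $\omega$ in $\C(\Sigma)$ is quasi-convex, and $d$ and $d_\Sigma$ are comparable on $\omega$. So (3), and the bounds on $e_\Sigma$ in (1) and (2), are standard properties of nearest point projections in hyperbolic spaces.

Let $V\ne\Sigma$. A quasi-geodesic spends a bounded time near $\partial V$, so (F1) and (F3) show that $\pi_V(\omega)$ is uniformly bounded. This proves (1). In (2), the segments $[x,p_\omega(x)]_\Sigma$ and $[z,p_\omega(z)]_\Sigma$ are far apart, and $\partial V$ cannot be near both. By (F3), one of $d_V(x,p_\omega(x))$ and $d_V(z,p_\omega(z))$ is bounded. In either case $e_V(x,p_\omega(x),z)$ is bounded.
\end{proof}

Let $X$ be a model of finite type and $o$ a vertex located at $1$. For $g,h\in G$, write $d_X(g,h)=d_X(go,ho)$.

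\begin{lem}\label{lem:sc}
There is $\lambda$ such that, for all large $N$, there is a $\lambda$-thick finite path $\omega$ from $1$ to an element $w$ satisfying
\[
d_X(1,w)=40N+O(1),\qquad \diam_X\,p_\omega(g\omega)\le4N\quad\text{for all }g\ne1 .
\]
The error term is independent of $N$.
\end{lem}
\begin{proof}
The action on $\C(\Sigma)$ is acylindrical \cite{Bow08}, and $G$ has no nontrivial finite normal subgroup. Hence there are pairwise non-commensurable loxodromic elements $f_1,\dots,f_{40}$, each generating its maximal virtually cyclic subgroup \cite[Section 5]{Hul16}. The images in $\C(\Sigma)$ of distinct cosets $g\langle f_i\rangle$ have uniformly bounded coarse intersections \cite[Theorem 6.8]{DGO17}.

Let $n_i$ be the least positive integer with $d_X(1,f_i^{n_i})\ge N$. Put $w_0=1$, $w_i=f_1^{n_1}\cdots f_i^{n_i}$ and $w=w_{40}$. Let $\omega$ be the concatenation of the blocks $\{w_{i-1}f_i^j:0\le j\le n_i\}$. In $\C(\Sigma)$ these blocks are long quasi-geodesics, with bounded Gromov products at the junctions. So $\omega$ is thick with a constant independent of $N$. By Lemmas \ref{lem:thick} and \ref{lem:metric}, $d_X$ is additive along $\omega$ up to a bounded error. Thus each block has diameter $N+O(1)$, and $d_X(1,w)=40N+O(1)$.

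Suppose that $p_\omega(g\omega)$ has diameter greater than $4N$. Then two consecutive full blocks of $\omega$, with indices $i$ and $i+1$, lie in a bounded neighborhood of $g\omega$ in $\C(\Sigma)$. Each has a long coarse intersection with one of the $40$ blocks of $g\omega$. For large $N$ the corresponding cosets coincide, and in particular their indices agree. Hence $g$ preserves both $w_i\langle f_i\rangle$ and $w_i\langle f_{i+1}\rangle$. This gives $w_i^{-1}gw_i\in\langle f_i\rangle\cap\langle f_{i+1}\rangle=\{1\}$.
\end{proof}

\subsection{Merging two orbits}

\begin{prop}\label{prop:merge}
If there is a model of finite type with $r\ge2$ orbits of vertices, then there is one with $r-1$ orbits.
\end{prop}
\begin{proof}
Let $X$ be such a model, and let $o,o'$ be distinct vertices located at $1$. Take $\omega$ and $w$ from Lemma \ref{lem:sc}, with $N$ large. Form $X'$ by identifying $go$ with $gwo'$ for every $g\in G$, and locate the identified vertex at $g$. Then $X'$ is a model with $r-1$ orbits. We use the same letters for vertices of $X$ and their images.

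A geodesic of $X'$ from $x$ to $z$ lifts to geodesics of $X$,
\[
[b_0,a_1],\ [b_1,a_2],\ \dots,\ [b_k,a_{k+1}],\qquad b_0=x,\quad a_{k+1}=z.
\]
For $1\le i\le k$, the vertices $a_i,b_i$ are identified and are located at the two ends of a translate $\omega_i$ of $\omega$. These translates are distinct, since a geodesic visits each vertex at most once. Below, $O(1)$ is independent of $N$.

\smallskip\noindent\textbf{Step 1: each $\omega_i$ separates $x$ from $z$.}
Put $p_i=p_{\omega_i}(b_{i-1})$ and $q_i=p_{\omega_i}(a_{i+1})$. As the path is geodesic in $X'$,
\[
d_X(b_{i-1},a_i)+d_X(b_i,a_{i+1})\le d_X(b_{i-1},p_i)+d_X(p_i,q_i)+d_X(q_i,a_{i+1}).
\]
By Lemmas \ref{lem:thick}(1) and \ref{lem:metric}, it follows that
\[
d_X(p_i,a_i)+d_X(b_i,q_i)\le d_X(p_i,q_i)+O(1).
\]
Since $d_X(a_i,b_i)=40N+O(1)$, we get $d_X(p_i,q_i)\ge20N-O(1)$.

We claim that $d_X(p_{\omega_i}(x),p_i)\le5N$ for all $i$. This is clear for $i=1$. If it holds for $i<k$, then $p_{\omega_i}(x)$ is at distance at least $11N-O(1)$ from $p_{\omega_i}(\omega_{i+1})$, because the latter set contains $q_i$ and has diameter at most $4N$. By Lemma \ref{lem:thick}(3), $p_{\omega_{i+1}}(x)$ is within $O(1)$ of $p_{\omega_{i+1}}(\omega_i)$. This set contains $p_{i+1}$ and has diameter at most $4N$, which proves the claim. By symmetry $d_X(p_{\omega_i}(z),q_i)\le5N$. For large $N$ we conclude that
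\begin{equation}\label{eq:separate}
d_X\bigl(p_{\omega_i}(x),p_{\omega_i}(z)\bigr)\ge9N\qquad(1\le i\le k).
\end{equation}

\smallskip\noindent\textbf{Step 2: locating the identity.}
Fix $N$ large, and suppose that $x,z$ are $K$-opposite. By \eqref{eq:separate}, the point $p_{\omega_i}(1)$ is far from $p_{\omega_i}(x)$ or from $p_{\omega_i}(z)$. Since $\omega_i$ has fixed diameter, Lemma \ref{lem:thick}(2) shows that $(x,b_i,1)$ or $(1,a_i,z)$ is uniformly aligned. The first alternative holds trivially for $i=0$, and the second for $i=k+1$. So for some $i$, both $(x,b_i,1)$ and $(1,a_{i+1},z)$ are aligned. By \eqref{eq:cocycle}, the vertices $b_i,a_{i+1}$ are $K'$-opposite, where $K'$ depends only on $K$.

\smallskip\noindent\textbf{Step 3: finite type.}
Choose a finite partition of the vertices of $X$ so that
\[
\Delta(u,v)=d_X(u,v)-d_X(u,o)-d_X(o,v)
\]
is constant on each product of parts containing a $K'$-opposite pair. Redefine $\Delta$ to be $\infty$ on all other products. Introduce the nonnegative costs
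\[
c(x,u)=d_{X'}(x,u)+d_X(u,o)-d_{X'}(x,o).
\]
For $K$-opposite $x,z$, we have
\[
d_{X'}(x,z)-d_{X'}(x,o)-d_{X'}(o,z)=\min_{u,v}\ \{c(x,u)+c(z,v)+\Delta(u,v)\}.
\]
Indeed, $\le$ follows from the triangle inequality, and Step 2 gives equality at $(u,v)=(b_i,a_{i+1})$. The left side is at most $0$, so it has finite rank by Lemma \ref{lem:min}. Lemma \ref{lem:upgrade} shows that $X'$ has finite type.
\end{proof}

\subsection{Proof of Theorem \ref{ThmC}}
By Theorem \ref{thm:model} and Proposition \ref{prop:merge}, there is a model $X$ of finite type whose vertices form one free orbit $Go$. Its metric is the word metric for the finite symmetric set $\bar S=\{s\in G:d_X(o,so)=1\}$.

Let $S$ consist of the nontrivial elements of $\Mod(\Sigma)$ with image in $\bar S\cup\{1\}$. Then $\|g\|_S=\|\bar g\|_{\bar S}$ for all $g\notin E$. Given $K$, pull back the partition for $\bar S$. On the products containing a $K$-opposite pair, the defect of $d_{\bar S}$ is bounded. So on these products, $x^{-1}z\in E$ occurs only for $x,z$ in a finite set. Make each element of this finite set, and each element of $E$, a part by itself. The resulting partition has the required property. \qed

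\section{Rational growth and strong contraction}\label{SecProofs}

Let $S$ be as in Theorem \ref{ThmC}, and put $e=e_{d_S}$. The definitions and lemmas of Section \ref{SecPrelim} and the results of Section \ref{SecRec} hold for $\Mod(\Sigma)$ with the same proofs, as does Lemma \ref{lem:thick}. By Lemma \ref{lem:metric}, there is $K$ such that any three points, taken in order along a word geodesic, are $K$-aligned.

\subsection{Proof of Theorem \ref{ThmA}}
Write $\bar w$ for the element represented by a word $w$. For geodesic words $w,v$, the word $wv$ is geodesic exactly when $e(\bar w^{-1},1,\bar v)=0$. By Lemma \ref{lem:metric}(2), there are finitely many possible sets of geodesic continuations of $w$. The Myhill--Nerode theorem gives (1).

Order $S$. For $s\in S$, let $Z_s$ be the set of $g$ for which $s$ is the first generator satisfying $\|gs^{-1}\|_S<\|g\|_S$. These sets are recognizable, and they partition $\Mod(\Sigma)\setminus\{1\}$. Put
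\[
\mathcal L=\{s_1\cdots s_n:\ n\ge0,\ \overline{s_1\cdots s_i}\in Z_{s_i}\text{ for }1\le i\le n\}.
\]
This language is prefix-closed and geodesic. By induction on word length, it represents every element exactly once.

Let $Z$ be any recognizable set. Choose a partition that witnesses recognizability of $Z$ and of all $Z_s$ for the constant $K$. Suppose that $w,w'\in\mathcal L$ and that $\bar w^{-1},\bar w'^{-1}$ lie in the same part. If $wv\in\mathcal L$, then every prefix $u$ of $v$ represents an element $K$-opposite to $\bar w^{-1}$. Hence $\bar w\bar u$ and $\bar w'\bar u$ belong to the same sets among $Z$ and the $Z_s$. It follows that $w'v\in\mathcal L$, and that it represents an element of $Z$ exactly when $wv$ does. By the Myhill--Nerode theorem, $\{w\in\mathcal L:\bar w\in Z\}$ is regular.

Taking $Z=\Mod(\Sigma)$ gives (2). The length generating function of a regular language is rational, and here it equals $\sum_{h\in Z}t^{\|h\|_S}$. The sets listed in (3) are recognizable by Lemma \ref{lem:stab} and Corollary \ref{cor:product}. \qed

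\subsection{Proof of Theorem \ref{ThmB}}
The projection of a word geodesic to $\C(Y)$ has bounded steps, and $e_Y\le K$ on all its ordered triples. By hyperbolicity it stays close to a geodesic and backtracks along it by a bounded amount. It is therefore an unparametrized quasi-geodesic with uniform constants. This proves (1).

For (2), the subgroup $H$ is thick. Write $p=p_H$. The set $\mathrm{Pr}^{\C}_H(x)$ lies at bounded distance from $p(x)$. By Lemmas \ref{lem:thick}(1) and \ref{lem:metric}, there is $c$ such that
\begin{equation}\label{eq:gate}
d_S(x,q)\ge d_S(x,p(x))+d_S(p(x),q)-c\qquad(q\in H).
\end{equation}
So every point of $\mathrm{Pr}^S_H(x)$ is within $c$ of $p(x)$. This is the bounded tracking assertion.

Finally, suppose that $p(x)$ and $p(z)$ are far enough apart for Lemma \ref{lem:thick}(2) to apply. After increasing $c$, that lemma and \eqref{eq:gate} give
\[
d_S(x,z)\ge d_S(x,p(x))+d_S(p(x),z)-c\ge d_S(x,H)+d_S(p(x),p(z))-2c .
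\]
If $d_S(x,z)\le d_S(x,H)$, it follows that $d_S(p(x),p(z))\le2c$. Hence $H$ is strongly contracting. \qed

\begin{thebibliography}{BKMM12}

\bibitem[Beh06]{Beh06} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BHS19]{BHS19} J. Behrstock, M. Hagen and A. Sisto, \emph{Hierarchically hyperbolic spaces II: combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

\bibitem[BKMM12]{BKMM12} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem[BM08]{BM08} J. Behrstock and Y. Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).

\bibitem[Ben69]{Ben69} M. Benois, \emph{Parties rationnelles du groupe libre}, C. R. Acad. Sci. Paris S\'er. A 269 (1969).

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

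\bibitem[Bow08]{Bow08} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).

\bibitem[Cal13]{Cal13} D. Calegari, \emph{The ergodic theory of hyperbolic groups}, Geometry and Topology Down Under, Contemp. Math. 597, 2013.

\bibitem[CW24]{CW24} M. Calvez and B. Wiest, \emph{Morse elements in Garside groups are strongly contracting}, Algebr. Geom. Topol. 24 (2024).

\bibitem[Can84]{Can84} J. Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata 16 (1984).

\bibitem[Cha95]{Cha95} R. Charney, \emph{Geodesic automation and growth functions for Artin groups of finite type}, Math. Ann. 301 (1995).

\bibitem[DGO17]{DGO17} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem[DR95]{DR95} V. Diekert and G. Rozenberg (eds.), \emph{The Book of Traces}, World Scientific, 1995.

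\bibitem[DY26]{DY26} L. Ding and W. Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

\bibitem[DR09]{DR09} M. Duchin and K. Rafi, \emph{Divergence of geodesics in Teichm\"uller space and the mapping class group}, Geom. Funct. Anal. 19 (2009).

\bibitem[Far06]{Far06} B. Farb, \emph{Some problems on mapping class groups and moduli space}, Problems on Mapping Class Groups and Related Topics, Proc. Sympos. Pure Math. 74, 2006.

\bibitem[GY22]{GY22} I. Gekhtman and W. Yang, \emph{Counting conjugacy classes in groups with contracting elements}, J. Topol. 15 (2022).

\bibitem[HHP23]{HHP23} T. Haettel, N. Hoda and H. Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. 27 (2023).

\bibitem[Ham06]{Ham06} U. Hamenst\"adt, \emph{Train tracks and the Gromov boundary of the complex of curves}, Spaces of Kleinian Groups, London Math. Soc. Lecture Note Ser. 329, 2006.

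\bibitem[Hul16]{Hul16} M. Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. 10 (2016).

\bibitem[Kla22]{Kla22} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).

\bibitem[Lan13]{Lan13} U. Lang, \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. 5 (2013).

\bibitem[MM99]{MM99} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Mos95]{Mos95} L. Mosher, \emph{Mapping class groups are automatic}, Ann. of Math. 142 (1995).

\bibitem[NR97]{NR97} W. Neumann and L. Reeves, \emph{Central extensions of word hyperbolic groups}, Ann. of Math. 145 (1997).

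\bibitem[RV21]{RV21} K. Rafi and Y. Verberne, \emph{Geodesics in the mapping class group}, Algebr. Geom. Topol. 21 (2021).

\bibitem[SZ]{SZ} A. Sisto and A. Zalloum, \emph{Morse subsets of injective spaces are strongly contracting}, arXiv:2208.13859.

\bibitem[Sto96]{Sto96} M. Stoll, \emph{Rational and transcendental growth series for the higher Heisenberg groups}, Invent. Math. 126 (1996).

\bibitem[Yan19]{Yan19} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. IMRN (2019), no. 23.

\end{thebibliography}

\end{document}
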